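\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Orb}{Orb}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OS}{\mathcal{O}_S}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\dg}{\deg_\gamma}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Integral Points in Orbits of H\'enon Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analog of Silverman's theorem on integral points in orbits for all polynomial automorphisms of the plane of dynamical degree greater than one. Namely, over a number field, each orbit contains only finitely many $S$-integral points of the complement of any given curve, and their number is bounded independently of the orbit. Moreover, we prove a height bound for such points that holds for finitely generated semigroups of H\'enon maps in every dimension. Finally, as an application, we show that the greatest prime factors of certain nonlinear recurrence sequences tend to infinity. All of these results are unconditional.
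\end{abstract}

\maketitle

\section{Introduction}

Silverman's theorem \cite{Silverman} is the dynamical counterpart of Siegel's theorem on integral points: if $\phi$ is a rational function of degree at least two over a number field and $\phi\circ\phi$ is not a polynomial, then every orbit of $\phi$ contains only finitely many $S$-integers. The proof pulls back the point at infinity by iterates of $\phi$ until Diophantine approximation applies. However, the corresponding problem in higher dimensions is largely open, since little is known about integral points on the complement of a hypersurface with few components. In this paper, we solve it for H\'enon maps, and hence for all polynomial automorphisms of the plane with exponential degree growth.

For an automorphism $f$, nothing is gained by pulling back. The complement of the curve $f^{-n}(C)$ is isomorphic to the complement of $C$, and it may well have a Zariski dense set of integral points. Any proof must therefore use the way in which orbits go to infinity.

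\begin{example}\label{eg:main}
A good case to keep in mind is the orbit of $(1,1)$ under $f(x,y)=(y,\,y^2+x)$. It consists of the pairs of consecutive terms of the sequence
\[1,\;1,\;2,\;5,\;27,\;734,\;538783,\;\dots\qquad\qquad a_{n+2}=a_{n+1}^2+a_n.\]
Given a nonconstant polynomial $g\in\Z[x,y]$, we ask whether infinitely many of the integers $g(a_n,a_{n+1})$ can be composed of primes from a fixed finite set. When $g=y+7$, for instance, the integers in question come from $S$-integral points of $\A^1\times\mathbb{G}_m$, and such points are plentiful.
\end{example}

To state our results, we need some notation. Let $K$ be a number field, let $S$ be a finite set of places of $K$ containing the archimedean ones, and let $\OS$ be the ring of $S$-integers. If $C\subset\A^2$ is the curve defined by a nonconstant polynomial $g\in K[x,y]$, then an \emph{$S$-integral point of $\A^2\smallsetminus C$} is a point $Q\in\OS^2$ with $g(Q)\in\OS^*$. The \emph{dynamical degree} of a polynomial automorphism $f$ is $\lim_n(\deg f^n)^{1/n}$.

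\begin{theorem}\label{thm:plane}
Let $f$ be a polynomial automorphism of $\A^2$ over $K$ of dynamical degree greater than one, and let $C=\{g=0\}$ be any curve in $\A^2$ over $K$. Then there is a constant $\kappa=\kappa(K,S,f,g)$ such that, for every $P\in K^2$, the orbit $\{f^n(P):n\in\Z\}$ contains at most $\kappa$ of the $S$-integral points of $\A^2\smallsetminus C$.
\end{theorem}

\begin{remark}
Each orbit is $S$-integral with respect to the line at infinity once $S$ is large. Hence, Theorem \ref{thm:plane} completely answers the finiteness question for these maps. Given a nonzero effective divisor $E$ on $\PP^2$, an infinite orbit contains an infinite $(E,S)$-integral subset for some $S$ if and only if $E$ is supported on the line at infinity.
\end{remark}

We briefly compare this with earlier work. For morphisms of projective space, Yasufuku \cite{Yasufuku} and Levin and Yasufuku \cite{LY} obtained general results by assuming the conjectures of Lang and Vojta. The unconditional results in \cite{GN,LY,Mello,MY} need hypotheses on the divisor or on the components of its pullbacks. Matsuzawa \cite{Mat1,Mat2} bounded local heights along orbits unconditionally for zero-dimensional subschemes. For divisors, his results either assume Vojta's conjecture or allow exceptions of Banach density zero. Recently, Huang and Xie \cite{HX} treated morphisms of $\PP^2$ and curves that avoid the exceptional locus. They ruled out infinitely many long runs of \emph{consecutive} integral points in a dense orbit, and they proved finiteness when the curve is invariant.

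The closest result that applies to H\'enon maps and arbitrary curves is due to Bell, Chen and Hossain \cite[Theorem 1.1]{BCH}. For any rational map $f$ and rational function $g$, they showed that the set of $n$ for which $g(f^n(P))$ lies in a finitely generated group is a finite union of arithmetic progressions together with a set of Banach density zero. The latter set can be infinite in general. For H\'enon maps, we show that the entire set is finite.

Our method applies in every dimension, and to several maps at once.

\begin{definition}
Let $k\geq2$. A \textbf{\emph{H\'enon map}} of $\A^k$ is a map of the form
\[\phi(x_1,\dots,x_k)=\big(x_2,\,\dots,\,x_k,\;c\,x_k^{d}+q(x_1,\dots,x_k)\big),\]
where:
\begin{enumerate}
\item[(1)] $c\neq0$, $d\geq2$, and $q$ is a polynomial of total degree less than $d$;
\item[(2)] $\partial q/\partial x_1$ is a nonzero constant.
\end{enumerate}
\end{definition}

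Condition (2) makes $\phi$ an automorphism. Given a set $\F$ of H\'enon maps, we write $\Orb_\F(P)$ for the set of images of $P$ under all finite compositions of elements of $\F$, including $P$ itself. In what follows, $h$ is the absolute logarithmic Weil height, and the notation $g(Q)\in\OS^*$ includes the requirement that $g$ is defined at $Q$.

\begin{theorem}\label{thm:main}
Let $\F$ be a finite set of H\'enon maps of $\A^k$ over $K$, and let $g\in K(x_1,\dots,x_k)$ be nonconstant. Then there is a constant $c_0=c_0(K,S,\F,g)$ such that
\[h(Q)\leq c_0\,\big(h(P)+1\big)\]
for all $P\in\OS^k$ and all $Q\in\Orb_\F(P)$ with $g(Q)\in\OS^*$.
\end{theorem}

\begin{corollary}\label{cor:group}
Let $\F$ and $g$ be as in Theorem \ref{thm:main}, let $P\in K^k$, and let $\Gamma\subset K^*$ be a finitely generated group. Then $g(Q)\in\Gamma$ for only finitely many $Q\in\Orb_\F(P)$.
\end{corollary}

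In particular, the question in Example \ref{eg:main} has a negative answer for every $g$.

\begin{corollary}\label{cor:primes}
Let $c,d,q$ define a H\'enon map of $\A^k$ with integer coefficients, and let $(a_n)$ be a non-periodic sequence of integers with
\[a_{n+k}=c\,a_{n+k-1}^{d}+q(a_n,\dots,a_{n+k-1})\qquad\text{for all $n\geq0$}.\]
Then for every nonconstant $g\in\Z[x_1,\dots,x_k]$, the integer $g(a_n,\dots,a_{n+k-1})$ is nonzero for large $n$, and its greatest prime factor tends to infinity with $n$.
\end{corollary}

\begin{remark}
The map $(x,y)\mapsto(2x,3y)$ shows that the hypothesis on the dynamical degree is needed in Theorem \ref{thm:plane}. Likewise, $x\mapsto x^2$ shows that Theorem \ref{thm:main} has no unrestricted analog for $k=1$. Since we use the Subspace Theorem, the constant $c_0$ is ineffective.
\end{remark}

Finally, we describe the proof. Along a sequence of counterexamples $Q_n$, the size of every rational function at a place of escape is governed by a degree, whose values are divisible by arbitrarily high powers of some prime $\ell$. Consequently, if $M$ is a power of $\ell$, then the $M$th root $w$ of $g$ can be approximated to any order by rational functions. On the other hand, the past coordinates of the orbit supply a large set $\U$ of polynomials of small degree, and the span of $\U$ grows by a bounded factor under the multiplications that we need. A dimension count then shows that most linear combinations of the products $w^iu$, with $u\in\U$, are small at $Q_n$. This contradicts the Subspace Theorem.

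Several of these ingredients have well-known antecedents. The use of filtered spaces of functions in the Subspace Theorem is due to Corvaja and Zannier \cite{CZ02,CZ04}, who also used truncated binomial series to approximate roots in \cite{CZ98}. For a single map of the plane, our degree is, up to sign and scaling, the eigenvaluation of Favre and Jonsson \cite{FJ}, and our basis is its expansion in key polynomials. Normalizing by the product of the degrees along a sequence of maps is standard in the theory of canonical heights for such sequences \cite{HH,Kaw07}. No results from these papers are needed below.

\section{Degrees Along Sequences of Maps}\label{sec:degree}

For a place $v$ of $K$, let $|\cdot|_v$ extend the usual absolute value on $\Q$, and let $n_v=[K_v:\Q_v]/[K:\Q]$. For a vector $Q$, let $\|Q\|_v$ be the largest absolute value of a coordinate, so that $h(Q)=\sum_vn_v\log^+\|Q\|_v$. We abbreviate $K[x_1,\dots,x_k]$ to $K[x]$ and its fraction field to $K(x)$.

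Theorem \ref{thm:main} only becomes stronger when $K$ and $S$ are enlarged. We therefore assume throughout this section and the next that the maps in $\F$ and their inverses have coefficients in $\OS$. We begin with a version of the usual filtration for H\'enon maps (compare \cite{BS}).

\begin{lemma}\label{lem:filtration}
For each place $v$ there is a constant $R_v\geq1$ with the following property. If $P\in K^k$ and $Q\in\Orb_\F(P)$ satisfy $\|Q\|_v>\max\{R_v,\|P\|_v\}$, then the last coordinate of $Q$ has absolute value $\|Q\|_v$.
\end{lemma}

\begin{proof}
Since $\F$ is finite and $\deg q<d$ for each of its elements, we may choose $R_v\geq1$ so that
\begin{equation}\label{eq:escape}
|x_k|_v=\|(x_1,\dots,x_k)\|_v>R_v\quad\Longrightarrow\quad|c\,x_k^d+q(x_1,\dots,x_k)|_v>|x_k|_v
\end{equation}
for all maps in $\F$. Put $R=\max\{R_v,\|P\|_v\}$. The claim is vacuous for $Q=P$. Suppose that it holds for $Q$, and that $\|\phi(Q)\|_v>R$ for some $\phi\in\F$. If $\|Q\|_v\leq R$, then only the last coordinate of $\phi(Q)$ can exceed $R$. If $\|Q\|_v>R$, then the last coordinate of $\phi(Q)$ exceeds $\|Q\|_v$ by (\ref{eq:escape}). In both cases the claim holds for $\phi(Q)$, and the lemma follows by induction.
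\end{proof}

Now fix an infinite sequence $\gamma=(\phi_j)_{j\geq1}$ of elements of $\F$, and let $c_j,d_j,q_j$ be the data defining $\phi_j$. We think of $\phi_1$ as the map applied most recently, of $\phi_2$ as the one before it, and so on. The last $k-1$ coordinates of $\phi_j^{-1}(x)$ are $x_1,\dots,x_{k-1}$. Hence, there are polynomials $y_0,y_1,y_2,\dots$ with coefficients in $\OS$ such that
\[(\phi_1\circ\dots\circ\phi_j)^{-1}=(y_{j+k-1},\dots,y_{j+1},y_j)\qquad\text{for all $j\geq0$}.\]
In particular, $y_{k-1},\dots,y_0$ are the coordinates $x_1,\dots,x_k$, and
\begin{equation}\label{eq:relation}
y_{j-1}=c_j\,y_j^{d_j}+q_j(y_{j+k-1},\dots,y_j)\qquad\text{for all $j\geq1$}.
\end{equation}

We attach two weights to the $y_j$. Let $\omega_0=1$ and $\omega_j=(d_1\cdots d_j)^{-1}$, and fix a real number $\theta>1$ such that $(d-1)\theta^{k-1}\leq d$ for every degree $d$ occurring in $\F$. For a finitely supported sequence $e=(e_0,e_1,\dots)$ of nonnegative integers, define
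\[y^e=\prod_{j\geq0}y_j^{e_j},\qquad\omega(e)=\sum_{j\geq0}e_j\omega_j,\qquad\nu(e)=\sum_{j\geq0}e_j\theta^j.\]
We say that $e$ and $y^e$ are \emph{standard} if $e_j<d_j$ for all $j\geq1$; there is no condition on $e_0$. By the existence and uniqueness of mixed radix expansions, $\omega$ is a bijection from the set of standard sequences onto the set of nonnegative elements of the group
\[\Lambda:=\bigcup_{j\geq0}\omega_j\Z\subset\Q.\]

\begin{lemma}\label{lem:straighten}
Every monomial $y^e$ is a $K$-linear combination of standard monomials $y^{e'}$ with $\nu(e')\leq\nu(e)$.
\end{lemma}

\begin{proof}
We use induction on $\sum_je_j$. If $e$ is not standard, then $e_j\geq d_j$ for some $j\geq1$. Using (\ref{eq:relation}), replace one factor $y_j^{d_j}$ by
\[c_j^{-1}\big(y_{j-1}-q_j(y_{j+k-1},\dots,y_j)\big).\]
Each monomial in this expression has at most $d_j-1$ factors, all of index at most $j+k-1$. Its $\nu$-weight is therefore at most $(d_j-1)\theta^{j+k-1}\leq d_j\theta^j$. Hence, the substitution lowers the number of factors and does not increase $\nu$.
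\end{proof}

We next show that $\omega$ measures the size of these monomials far out in an orbit.

\begin{definition}
A sequence of points $Q_n\in\OS^k$, of heights $h_n=h(Q_n)$, \textbf{\emph{escapes along}} $\gamma$ if there are points $P_n\in\OS^k$ such that:
\begin{enumerate}
\item[(1)] $h_n/(h(P_n)+1)\to\infty$;
\item[(2)] for each $j\geq0$, the point $Q_n^{(j)}:=(\phi_1\circ\dots\circ\phi_j)^{-1}(Q_n)$ lies in $\Orb_\F(P_n)$ for all large $n$;
\item[(3)] the limit $\tau_v=\lim_n(\log^+\|Q_n\|_v)/h_n$ exists for each $v\in S$.
\end{enumerate}
\end{definition}

For the rest of this section, we assume that such a sequence is given, and we let $T=\{v\in S:\tau_v>0\}$. From now on, all asymptotic estimates refer to large $n$, and their implied constants may depend on everything except $n$. Since $Q_n$ is $S$-integral, we have $\sum_{v\in S}n_v\tau_v=1$. Therefore $T$ is nonempty, and
\begin{equation}\label{eq:T}
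\sum_{v\in T}n_v\log\|Q_n\|_v=(1+o(1))h_n,\qquad\quad\log^+\|Q_n\|_v=o(h_n)\;\;\text{for $v\in S\smallsetminus T$}.
\end{equation}

\begin{lemma}\label{lem:growth}
If $v\in T$ and $j\geq0$, then $|y_j(Q_n)|_v\asymp\|Q_n\|_v^{\omega_j}$.
\end{lemma}

\begin{proof}
The map $\phi_1\circ\dots\circ\phi_j$ has degree at most $1/\omega_j$ and sends $Q_n^{(j)}$ to $Q_n$. Hence,
\[\log^+\|Q_n^{(j)}\|_v\geq\omega_j\log^+\|Q_n\|_v-O(1)=(\omega_j\tau_v+o(1))h_n.\]
On the other hand, $\log^+\|P_n\|_v\leq h(P_n)/n_v=o(h_n)$. Therefore, Lemma \ref{lem:filtration} applies to $Q_n^{(j)}$ for large $n$, and it shows that
\[|y_j(Q_n)|_v=\|Q_n^{(j)}\|_v\longrightarrow\infty.\]
In particular, $|y_0(Q_n)|_v=\|Q_n\|_v$. Moreover, for $j\geq1$ the first term on the right side of (\ref{eq:relation}) dominates, since $\deg q_j<d_j$. Thus $|y_{j-1}(Q_n)|_v\asymp|y_j(Q_n)|_v^{d_j}$, and the lemma follows by induction on $j$.
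\end{proof}

\begin{proposition}\label{prop:degree}
The standard monomials form a $K$-basis of $K[x]$. For nonzero $r\in K[x]$, let $\dg(r)$ and $\nu(r)$ be the largest values of $\omega(e)$ and $\nu(e)$ among the standard monomials $y^e$ occurring in $r$. Then the following statements hold:
\begin{enumerate}
\item[\textup{(a)}] The function $\dg$ extends to a homomorphism $K(x)^*\to\Lambda$. With the convention $\dg(0)=-\infty$, it satisfies $\dg(r+s)\leq\max\{\dg(r),\dg(s)\}$, with equality when $\dg(r)\neq\dg(s)$.
\item[\textup{(b)}] Every $r\in K(x)^*$ is defined and nonzero at $Q_n$ for all large $n$, and
\[|r(Q_n)|_v\asymp\|Q_n\|_v^{\dg(r)}\qquad\text{for all $v\in T$}.\]
\item[\textup{(c)}] If $\dg(r)=0$, then $\dg(r-\lambda)<0$ for some $\lambda\in K^*$.
\item[\textup{(d)}] $\nu(rs)\leq\nu(r)+\nu(s)$ for all nonzero $r,s\in K[x]$.
\end{enumerate}
\end{proposition}

\begin{proof}
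The standard monomials span $K[x]$ by Lemma \ref{lem:straighten}. For $v\in T$, Lemma \ref{lem:growth} gives $|y^e(Q_n)|_v\asymp\|Q_n\|_v^{\omega(e)}$. Distinct standard sequences have distinct values of $\omega$, so in any nontrivial linear combination of standard monomials, a single term dominates at $Q_n$. This proves linear independence, as well as (b) for polynomials. It follows from (b) that $\dg(rs)=\dg(r)+\dg(s)$ for polynomials. The inequality in (a), with its case of equality, is clear for polynomials from the definition. We obtain (a) and (b) in general by taking quotients.

If $\dg(r)=0$, then the numerator and denominator of $r$ have the same leading standard monomial, and we take $\lambda$ to be the ratio of its two coefficients. This proves (c). Finally, (d) follows from Lemma \ref{lem:straighten}.
\end{proof}

\begin{remark}\label{rem:extend}
The basis and the functions $\dg$ and $\nu$ depend only on $\gamma$ and $\theta$. Moreover, an escaping sequence remains one if we pass to a subsequence, enlarge $S$, or replace $K$ by a finite extension and $S$ by the set of places above it. We use these reductions freely.
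\end{remark}

We conclude this section with the count on which the proof rests. Fix a positive element $D\in\Lambda$. For $B\geq1$, define
\[\U(B)=\big\{y^e:\;e\text{ is standard},\;\;\omega(e)<D,\;\;\nu(e)\leq B\big\}\qquad\text{and}\qquad N(B)=\#\,\U(B).\]

\begin{lemma}\label{lem:count}
The numbers $N(B)$ are finite and positive, and they have the following properties:
\begin{enumerate}
\item[\textup{(a)}] There is a constant $B_0>0$ such that, for all $\alpha\in\mathbb{R}$ and $B\geq1$, at most $N(B+B_0)$ standard sequences $e$ satisfy $\alpha\leq\omega(e)<\alpha+D$ and $\nu(e)\leq B$.
\item[\textup{(b)}] For every $B'>0$ there exists $B\geq1$ with $N(B+B')\leq2N(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $N(B)\geq1$, since $1\in\U(B)$. Let $d$ be the largest degree occurring in $\F$. If $\nu(e)\leq B$, then $e_j=0$ for $j>\log_\theta B$. Hence,
\[N(B)\leq(D+1)\,d^{\log_\theta B},\]
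so that $N$ grows at most polynomially. If (b) failed for some $B'$, then we would have $N(1+mB')\geq2^m$ for all $m\geq0$, which is impossible.

As for (a), choose $J$ with $D\in\omega_J\Z$. Given a standard $e$, let $e'$ be the standard sequence with $0\leq\omega(e')<D$ and $\omega(e')\equiv\omega(e)\pmod{D\Z}$. The tail $\sum_{j>J}e_j\omega_j$ is the least nonnegative residue of $\omega(e)$ modulo $\omega_J\Z$, and likewise for $e'$. The two tails are therefore equal, and so $e_j'=e_j$ for all $j>J$. Hence,
\[\nu(e')\leq\nu(e)+B_0,\qquad\text{where}\qquad B_0=D+\sum_{j=1}^Jd_j\theta^j.\]
Since $e\mapsto e'$ is injective on the range $\alpha\leq\omega(e)<\alpha+D$, this proves (a).
\end{proof}

\section{$S$-units in Semigroup Orbits}\label{sec:main}

Our main Diophantine tool is the Subspace Theorem of Schmidt and Schlickewei, in its form for $S$-integral vectors; see \cite[Corollary 7.2.5]{BG}.

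\begin{theorem}[Subspace Theorem]\label{thm:subspace}
For each $v\in S$, let $L_{v,1},\dots,L_{v,m}$ be linearly independent linear forms in $m$ variables over $K$, and let $\epsilon>0$. Then the vectors $z\in\OS^m$ satisfying
\[\sum_{v\in S}n_v\sum_{i=1}^m\log|L_{v,i}(z)|_v\leq-\epsilon\,h(z)\]
lie in finitely many proper linear subspaces of $K^m$. Here $\log0=-\infty$.
\end{theorem}

We apply this result on a cyclic cover of $\A^k\smallsetminus\{g=0,\infty\}$. The next lemma shows that the root defining the cover is well approximated by a rational function at the places of $T$.

\begin{lemma}\label{lem:root}
Let $(Q_n)$ escape along $\gamma$, and let $g\in K(x)^*$ have degree $D=\dg(g)>0$. Suppose that $M\geq2$ is an integer with $D/M\in\Lambda$. Then there exist $\rho\in K(x)^*$ and $\lambda\in K^*$ such that
\[\dg(\rho)=D/M\qquad\text{and}\qquad\dg\big(g/\rho^M-\lambda\big)\leq-3D.\]
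Moreover, suppose that $K$ contains all $M$th roots of $\lambda$, and that $g(Q_n)=w_n^M$ with $w_n\in K$. Then, after passing to a subsequence, there are constants $\zeta_v\in K^*$ such that
\begin{equation}\label{eq:root}
\Big|\frac{w_n}{\zeta_v\,\rho(Q_n)}-1\Big|_v\ll\|Q_n\|_v^{-3D}\qquad\text{for all $v\in T$}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu$ be the standard monomial of degree $D/M$. By Proposition \ref{prop:degree}(c), we can write $g=\lambda\mu^M(1+\eta)$ with $\lambda\in K^*$ and $\dg(\eta)<0$. Choose an integer $s\geq1$ with $s\dg(\eta)\leq-3D$. Truncating the binomial series gives a polynomial $\Pi\in\Q[t]$ with $\Pi(0)=1$ and $\Pi(t)^M\equiv1+t\pmod{t^s}$. Put $\rho=\mu\,\Pi(\eta)$. Since $\dg(\Pi(\eta))=0$, we have $\dg(\rho)=D/M$, and
\[\frac{g}{\rho^M}-\lambda=\lambda\cdot\frac{1+\eta-\Pi(\eta)^M}{\Pi(\eta)^M}\]
has degree at most $s\dg(\eta)\leq-3D$.

For the second statement, let $\xi_n=w_n/\rho(Q_n)$ and let $v\in T$. Proposition \ref{prop:degree}(b) gives
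\[\prod_{\zeta^M=\lambda}|\xi_n-\zeta|_v=|\xi_n^M-\lambda|_v\ll\|Q_n\|_v^{-3D}.\]
The $M$ roots $\zeta$ are distinct, so all factors except the smallest are bounded away from zero. After passing to a subsequence, the smallest factor comes from a root $\zeta_v$ that does not depend on $n$. This proves (\ref{eq:root}).
\end{proof}

\begin{proof}[(Proof of Theorem \ref{thm:main})]
Suppose that the theorem is false. Then there are points $P_n\in\OS^k$ and $Q_n\in\Orb_\F(P_n)$ with
\[g(Q_n)\in\OS^*\qquad\text{and}\qquad h_n:=h(Q_n)\geq n\,(h(P_n)+1).\]
Write $Q_n=\phi_{n,1}\circ\dots\circ\phi_{n,l_n}(P_n)$ with $\phi_{n,j}\in\F$. Each map in $\F$ increases $h+1$ by at most a constant factor, so $l_n\to\infty$. Since $\F$ is finite, a diagonal argument gives a subsequence along which, for each $j$, the map $\phi_{n,j}$ is eventually equal to a fixed $\phi_j\in\F$. Passing to a further subsequence, we may assume that the limits $\tau_v$ exist. Then $(Q_n)$ escapes along $\gamma=(\phi_j)_{j\geq1}$, and the results of Section \ref{sec:degree} apply. Note also that $h(r(Q_n))=O(h_n)$ for each fixed $r\in K(x)$.

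\medskip
\noindent\emph{Step 1: Normalizing $g$.} Choose a prime $\ell$ that divides infinitely many of the $d_j$. Then $\ell\Lambda=\Lambda$. Since $g$ is nonconstant, unique factorization lets us write $g=c\,g_0^{\ell^a}$, where $c\in K^*$, $a\geq0$, and some irreducible polynomial occurs in $g_0$ with exponent prime to $\ell$. Enlarge $S$ so that $c\in\OS^*$. Then $g_0(Q_n)\in\OS^*$, and we replace $g$ by $g_0$. Replacing $g$ by $1/g$ if necessary, we may also assume that $D:=\dg(g)\geq0$.

An irreducible polynomial over $K$ remains squarefree over any finite extension $K'$. Hence, $K'(x)$ has a discrete valuation at which the order of $g$ is prime to $\ell$. If $M$ is a power of $\ell$, then adjoining an $M$th root of $g$ produces ramification index divisible by $M$ above this valuation. Therefore,
\begin{equation}\label{eq:irreducible}
W^M-g\;\text{ is irreducible in $K'(x)[W]$, for every such $M$ and $K'$.}
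\end{equation}

\medskip
\noindent\emph{Step 2: The case $D=0$.} By Proposition \ref{prop:degree}(c), there is $\lambda\in K^*$ with $\dg(g-\lambda)<0$. This degree is finite because $g$ is nonconstant. Consider the vectors $z_n=(1,g(Q_n))\in\OS^2$. Take the linear forms $Z_1$ and $Z_2-\lambda Z_1$ at the places of $T$, and $Z_1$ and $Z_2$ at the other places of $S$. By the product formula for the $S$-unit $g(Q_n)$, Proposition \ref{prop:degree}(b) and (\ref{eq:T}), the double sum in Theorem \ref{thm:subspace} equals
\[\sum_{v\in T}n_v\big(\log|g(Q_n)-\lambda|_v-\log|g(Q_n)|_v\big)=\big(\dg(g-\lambda)+o(1)\big)h_n.\]
Since $h(z_n)=O(h_n)$, infinitely many $z_n$ lie on one line through the origin. Thus $g-\lambda'$ vanishes at infinitely many $Q_n$ for some $\lambda'\in K$, contrary to Proposition \ref{prop:degree}(b). From now on, we assume that $D>0$.

\medskip
\noindent\emph{Step 3: The space of auxiliary functions.} Fix a power $M\geq9$ of $\ell$. Then $D/M\in\Lambda$, and Lemma \ref{lem:root} provides $\rho$ and $\lambda$. Extend $K$ by all $M$th roots of $\lambda$ and by $M$th roots of a finite set of generators of $\OS^*$, and replace $S$ and $T$ by the sets of places above them. Then
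\[g(Q_n)=w_n^M\qquad\text{with}\qquad w_n\in\OS^*,\]
and we may assume that (\ref{eq:root}) holds.

Choose a nonzero polynomial $\Delta\in K[x]$ such that $\Delta\rho^i\in K[x]$ for all $|i|\leq M$, and let $B_1=\max_{|i|\leq M}\nu(\Delta\rho^i)$. By Lemma \ref{lem:count}(b), we can now choose $B\geq1$ with
\begin{equation}\label{eq:folner}
N(B+B_1+B_0)\leq2N(B).
\end{equation}
Write $\U=\U(B)$ and $N=N(B)$. Let $w$ be a root of $W^M-g$ in an extension of $K(x)$, and let $V$ be the $K$-span of the elements
\[w^iu,\qquad-M\leq i\leq M,\quad u\in\U.\]
These elements are linearly independent over $K$. To see this, write $i=i_0+Mj$ with $0\leq i_0<M$, so that $w^iu=w^{i_0}g^ju$. The powers $w^{i_0}$ are linearly independent over $K(x)$ by (\ref{eq:irreducible}). Moreover, the functions $g^ju$ have distinct degrees $jD+\dg(u)$, because the elements of $\U$ have distinct degrees in $[0,D)$. Hence,
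\[m:=\dim V=(2M+1)N.\]

Now consider the vectors
\[z_n=\big(w_n^i\,u(Q_n)\big)_{|i|\leq M,\;u\in\U}.\]
They lie in $\OS^m$, since $w_n$ is an $S$-unit and each $u$ has coefficients in $\OS$. They also satisfy $h(z_n)=O(h_n)$. We view an element $F=\sum a_{i,u}w^iu$ of $V$ as the linear form with coefficients $a_{i,u}$, so that $F(z_n)=\sum a_{i,u}w_n^iu(Q_n)$. In this way, each basis of $V$ gives $m$ independent linear forms.

\medskip
\noindent\emph{Step 4: The places of $T$.} Let $v\in T$, and define a $K$-linear map
\[E_v:V\longrightarrow K(x),\qquad E_v(w^iu)=\zeta_v^i\rho^iu.\]
Each $\rho^iu$ has degree $iD/M+\dg(u)<2D$. Furthermore, (\ref{eq:root}) shows that $w_n^i$ differs from $\zeta_v^i\rho(Q_n)^i$ by a relative error $O(\|Q_n\|_v^{-3D})$. Therefore, for each $F\in V$,
\[\big|F(z_n)-E_v(F)(Q_n)\big|_v\ll\|Q_n\|_v^{-D}.\]
Let $V_v$ be the subspace of those $F\in V$ with $\dg(E_v(F))<-D$. Proposition \ref{prop:degree}(b) now gives
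\begin{equation}\label{eq:sizes}
|F(z_n)|_v\ll\|Q_n\|_v^{2D}\;\;\text{for $F\in V$},\qquad\quad|F(z_n)|_v\ll\|Q_n\|_v^{-D}\;\;\text{for $F\in V_v$}.
\end{equation}

We claim that $V_v$ has codimension at most $6N$. For any $F\in V$, the product $\Delta E_v(F)$ is a polynomial. By Proposition \ref{prop:degree}(a) and (d), every standard monomial $y^e$ occurring in it satisfies
\[\omega(e)<\dg(\Delta)+2D\qquad\text{and}\qquad\nu(e)\leq B+B_1.\]
Moreover, $F\in V_v$ if and only if the coefficient of $y^e$ vanishes for all such $e$ with $\omega(e)\geq\dg(\Delta)-D$. The relevant values of $\omega(e)$ lie in three half-open intervals of length $D$. By Lemma \ref{lem:count}(a) and (\ref{eq:folner}), the number of linear conditions is thus at most $3N(B+B_1+B_0)\leq6N$, as claimed.

Choose a basis $L_{v,1},\dots,L_{v,m}$ of $V$ that contains a basis of $V_v$. By (\ref{eq:sizes}),
\begin{equation}\label{eq:gain}
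\begin{split}
\sum_{i=1}^m\log|L_{v,i}(z_n)|_v&\leq\big(2D\cdot6N-D(m-6N)\big)\log\|Q_n\|_v+O(1)\\
&=(17-2M)DN\log\|Q_n\|_v+O(1)\\
&\leq-DN\log\|Q_n\|_v+O(1).
\end{split}
\end{equation}

\medskip
\noindent\emph{Step 5: The remaining places.} For $v\in S\smallsetminus T$, let $L_{v,1},\dots,L_{v,m}$ be the original basis $w^iu$. The range of exponents $i$ is symmetric about zero, so the powers of $w_n$ cancel. Hence, (\ref{eq:T}) implies that
\begin{equation}\label{eq:loss}
\sum_{i=1}^m\log|L_{v,i}(z_n)|_v=(2M+1)\sum_{u\in\U}\log|u(Q_n)|_v\leq o(h_n).
\end{equation}

\medskip
\noindent\emph{Step 6: Conclusion.} Combining (\ref{eq:T}), (\ref{eq:gain}) and (\ref{eq:loss}), we obtain
\[\sum_{v\in S}n_v\sum_{i=1}^m\log|L_{v,i}(z_n)|_v\leq-(DN+o(1))\,h_n.\]
Since $h(z_n)=O(h_n)$, the right side is at most $-\epsilon\,h(z_n)$ for some fixed $\epsilon>0$ and all large $n$. Therefore, by Theorem \ref{thm:subspace}, there is a nonzero $F\in V$ such that $F(z_n)=0$ for infinitely many $n$.

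Using $w^M=g$, write $F=G(w)$, where $G\in K(x)[W]$ is nonzero and has degree less than $M$ in $W$. Since $w_n^M=g(Q_n)$, we have $F(z_n)=G(Q_n,w_n)$ for large $n$. On the other hand, (\ref{eq:irreducible}) gives an identity
\[A_1G+A_2\,(W^M-g)=1\qquad\text{with $A_1,A_2\in K(x)[W]$}.\]
By Proposition \ref{prop:degree}(b), all coefficients in this identity are defined at $Q_n$ for large $n$. Evaluating at $(Q_n,w_n)$ for a large $n$ with $F(z_n)=0$ yields $0=1$. This contradiction proves the theorem.
\end{proof}

\begin{proof}[(Proof of Corollary \ref{cor:group})]
Choose $S$ so that $P\in\OS^k$ and $\Gamma\subset\OS^*$. The points in question lie in $K^k$ and have bounded height by Theorem \ref{thm:main}. Hence, there are finitely many of them by Northcott's theorem.
\end{proof}

\begin{proof}[(Proof of Corollary \ref{cor:primes})]
The points $(a_n,\dots,a_{n+k-1})$ form the forward orbit of a point under a H\'enon map. They are distinct, since the map is injective and the sequence is not periodic. Applying Corollary \ref{cor:group} to $g+1$ and $\Gamma=\{1\}$ shows that $g$ vanishes at only finitely many of them. Now apply it to $g$ and to the group generated by $-1$ and the primes up to any given bound.
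\end{proof}

\section{Integral Points in the Plane}\label{sec:plane}

To pass from Theorem \ref{thm:main} to Theorem \ref{thm:plane}, we use two known facts about a polynomial automorphism $f$ of $\A^2$ over $K$ of dynamical degree $\delta>1$.

The first is the classification of Friedland and Milnor \cite[Theorem 2.6]{FM}: the map $f$ is conjugate, by a polynomial automorphism, to a composition of maps $(x,y)\mapsto(y,\,p(y)-ax)$ with $\deg p\geq2$ and $a\neq0$. These are H\'enon maps in our sense, and $\delta\geq2$ is the product of their degrees. The result is stated over $\mathbb{C}$. However, once all degrees are fixed, it asserts that a finite system of polynomial equations and inequations over $K$ has a solution. It therefore holds over a finite extension of $K$.

The second is the existence of Kawaguchi's canonical height \cite[Theorem A]{Kaw06}. This is a function $\hat h:\A^2(\overline{K})\to\mathbb{R}$ such that
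\begin{equation}\label{eq:kawaguchi}
a_1h-b_1\leq\hat h\leq a_2h+b_2\qquad\text{and}\qquad\hat h\circ f+\hat h\circ f^{-1}=(\delta+\delta^{-1})\,\hat h
\end{equation}
for some positive constants $a_1,a_2,b_1,b_2$.

\begin{proof}[(Proof of Theorem \ref{thm:plane})]
We are free to enlarge $K$ and $S$. The inverse of $f$ also has dynamical degree $\delta$. Hence, we may assume that there are automorphisms $\psi_+$ and $\psi_-$ over $K$ such that $\psi_+^{-1}f\psi_+$ and $\psi_-^{-1}f^{-1}\psi_-$ are compositions of H\'enon maps over $K$. We may also assume that $f$, $\psi_+$, $\psi_-$ and their inverses have coefficients in $\OS$.

Apply Theorem \ref{thm:main} to each of these two sets of H\'enon maps, with the functions $g\circ\psi_+$ and $g\circ\psi_-$ respectively. A fixed polynomial automorphism changes $h+1$ by at most a constant factor. In view of (\ref{eq:kawaguchi}), we obtain a constant $c_1\geq1$ such that
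\begin{equation}\label{eq:twosided}
\hat h(f^n(P))\leq c_1\max\{\hat h(P),1\}
\end{equation}
whenever $P\in\OS^2$, $n\in\Z$ and $g(f^n(P))\in\OS^*$.

Now consider an orbit that contains an $S$-integral point of $\A^2\smallsetminus C$. The whole orbit then lies in $\OS^2$. By Northcott's theorem, we may choose its basepoint $P$ so that $\hat h(P)$ is minimal. Put $t_n=\hat h(f^n(P))$.

If $t_0<1$, then (\ref{eq:twosided}) places all of the integral points of the orbit in the set $\{Q\in K^2:\hat h(Q)\leq c_1\}$. This set is finite and does not depend on the orbit.

Suppose instead that $t_0\geq1$. We have $t_1\geq t_0$ by minimality. Moreover, if $t_n\geq t_{n-1}>0$, then (\ref{eq:kawaguchi}) gives
\[t_{n+1}=(\delta+\delta^{-1})t_n-t_{n-1}\geq(\delta+\delta^{-1}-1)\,t_n\geq\tfrac32\,t_n.\]
The same argument applies to negative $n$, so that $t_n\geq(3/2)^{|n|-1}t_0$ for all $n\in\Z$. By (\ref{eq:twosided}), the point $f^n(P)$ can be integral only if $(3/2)^{|n|-1}\leq c_1$. In both cases, the number of integral points is bounded independently of the orbit, as claimed.
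\end{proof}

In dimension one, Silverman's method also shows that the local heights along an orbit are negligible compared with the global height. Our argument does not give this refinement, since we need $g(Q)$ to be an $S$-unit in order to extract its $M$th root in a fixed number field. We therefore end with the following case of the dynamical Lang--Siegel problem \cite{Mat2}, which we leave open.

\begin{question}
Let $f$ and $g$ be as in Theorem \ref{thm:plane}, let $P\in K^2$ be non-periodic, and let $v$ be a place of $K$. Is it true that $\log^+|1/g(f^n(P))|_v=o\big(h(f^n(P))\big)$ as $n\to\infty$?
\end{question}

\end{document}
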